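\documentclass[10pt]{amsart}
\usepackage{amssymb}
\usepackage[centertags]{amsmath}
\usepackage{amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{fact}[thm]{Fact}
\newtheorem{defn}[thm]{Definition}

\newcommand{\ff}{\mathbb{F}}
\newcommand{\ee}{\varepsilon}
\newcommand{\dens}{\mathrm{dens}}
\newcommand{\ch}{\mathrm{Ch}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\mdhj}{\mathrm{MDHJ}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\fF}{\mathfrak{F}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\begin{document}

\title{Configurations of subspaces with Tur\'an density zero}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which configurations of subspaces of a finite vector space, and more generally of chains of subspaces, occur in
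every dense family: they are the ones with a common complement. All other configurations have Tur\'an density at least an explicit
constant, which is sharp for finite collections of configurations. We obtain the same classification for hyperbolic quadrics.
It rests on a partial form of the density polynomial Hales--Jewett Conjecture, valid for all alphabets and all degrees.
\end{abstract}

\maketitle


\section{Introduction}

Some terminology is needed in order to state the results. Throughout, $\ff$ is a field with $q$ elements, and
$\tau=(t_0,\dots,t_h)$ is a fixed sequence of integers with $0=t_0<\dots<t_h$. We write $j=t_h$. A \textit{chain} in a vector space $V$
over $\ff$ is a sequence $L=(L_0\subseteq\dots\subseteq L_h)$ of subspaces with $\dim (L_i/L_0)=t_i$ for every $i$. Its \textit{level}
is $\dim L_0$. For integers $r,p\geq 0$ let $\ch(r,p)$ be the set of chains of level $r$ in $\ff^{r+j+p}$. The two main cases are
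$\tau=(0)$ and $\tau=(0,1)$, which give the vertices and the edges of the covering graph of the lattice of subspaces.
The \textit{density} of a subset $A$ of a finite set $\Omega$ is $\dens(A)=|A|/|\Omega|$.

A \textit{configuration} is a nonempty subset $\cF$ of some $\ch(s,s')$. To form a \textit{copy} of $\cF$ in $V$, take subspaces
$U\subseteq W\subseteq V$ and a linear isomorphism $\ff^{s+j+s'}\to W/U$, and lift the images of the members of $\cF$ to $W$.
If $\fF$ is a nonempty finite collection of configurations, then $\ex(r,p,\fF)$ is the largest density of a subset of $\ch(r,p)$
that contains no copy of a member of $\fF$. This quantity is non-increasing in $r$ and in $p$, and the \textit{Tur\'an density}
of $\fF$ is
\[ \pi(\fF)=\lim_{r,p\to\infty}\ex(r,p,\fF). \]

\begin{defn} \label{d1}
Let $L$ and $K$ be chains in a space of dimension $r+j+p$, of levels $r$ and $p$ respectively. We say that $L$ is
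\emph{transversal} to $K$ if
\begin{equation} \label{e1}
L_0\cap K_h=0 \ \ \text{ and } \ \ (L_i\cap K_h)+K_0=K_i \ \text{ for every } i\in\{0,\dots,h\}.
\end{equation}
A configuration is \emph{affine} if all its members are transversal to one chain $K$.
\end{defn}

For vertices, \eqref{e1} says that $K_0$ is a complement of $L_0$. For edges, it says that $K_1$ is a complement of $L_0$ and $K_0$ is
a complement of $L_1$. Finally, we set
\begin{equation} \label{e2}
\eta_a=\prod_{i=1}^a(1-q^{-i}), \ \ \eta=\prod_{i=1}^\infty(1-q^{-i}) \ \ \text{ and } \ \ \gamma=\frac{\eta\,\eta_j}{|\ch(0,0)|}.
\end{equation}
Thus $\gamma=\eta$ for vertices and $\gamma=(1-q^{-1})\eta$ for edges. Our main result is the following.

\begin{thm} \label{t2}
Let $\fF$ be a nonempty finite collection of configurations. If some member of $\fF$ is affine, then $\pi(\fF)=0$. Otherwise
$\pi(\fF)\geq\gamma$. Moreover, $\gamma$ is the infimum of the positive values of $\pi$.
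\end{thm}

The model for such a statement is the theorem of P. Erd\H{o}s \cite{E} that a $k$-uniform hypergraph has Tur\'an density zero if
it is $k$-partite, and at least $k!/k^k$ otherwise. For sets of \textit{points} of a projective space the analogous classification
follows from the work of H. Furstenberg and Y. Katznelson \cite{FK1,FK2}; see J. Bonin and H. Qin \cite{BQ}. In that case
J. Geelen and P. Nelson \cite{GN} computed all Tur\'an densities. For subspaces of arbitrary dimension the coloring problem is settled
by the Graham--Leeb--Rothschild Theorem \cite{GLR}, by which every configuration of vertices is Ramsey. We know of no earlier
classification of the configurations for which the density version holds, either for vertices or for edges.

The corresponding question for the Boolean lattice asks which configurations have Tur\'an density zero in the hypercube. It has been
studied extensively, see \cite{JT,BLM} for vertices and \cite{C,Ax} for edges, and to our knowledge it has no complete answer.
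D. Ellis, M.-R. Ivan and I. Leader \cite{EIL} discovered that linear independence over a finite field produces dense sets that
avoid many configurations, and A. Grebennikov and J. P. Marciano \cite{GM} adapted their construction to edges. The examples behind the
lower bound in Theorem \ref{t2} are the subspace counterparts of these constructions. The theorem says that, for subspaces, there is
no other obstruction. For instance, the hexagon has density zero exactly when $q\geq 3$, and a ``daisy'' has density zero exactly when
an MDS code with the same parameters exists; see Section 7.

We next turn to hyperbolic quadrics. Let $H_n$ be the space $\ff^n\oplus\ff^n$ with the quadratic form $Q(x,y)=x\cdot y$, and let
$\cG_n$ be the set of its \textit{generators}, that is, of its totally singular subspaces of dimension $n$. A configuration is now a
nonempty subset of some $\cG_m$. Its copies in $\cG_n$ are obtained from isometries $H_m\to U^\perp/U$, where $U\subseteq H_n$ is totally
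singular of dimension $n-m$. Let $\ex^+(n,\fF)$ be the largest density of a subset of $\cG_n$ with no copy of a member of $\fF$, and let
$\pi^+(\fF)$ be its limit. We call a configuration $\cF\subseteq\cG_m$ \textit{affine} if some generator of $H_m$ meets every member of
$\cF$ trivially.

\begin{thm} \label{t3}
Let $\fF$ be a nonempty finite collection of configurations of generators. If some member of $\fF$ is affine, then $\pi^+(\fF)=0$.
Otherwise
\[ \pi^+(\fF)\geq\gamma^+:=\prod_{i=0}^\infty(1+q^{-i})^{-1}. \]
Moreover, $\gamma^+$ is the infimum of the positive values of $\pi^+$.
\end{thm}

The patterns in Theorem \ref{t3} are quadratic, and they lead to polynomial words. Write $[n]=\{1,\dots,n\}$ and let $k,d,t$ be
positive integers. Let $X_1,\dots,X_t$ be nonempty subsets of $[n]$ with $\max X_i<\min X_{i+1}$ for $i<t$, and let $X$ be their union.
For $e=(e_1,\dots,e_d)\in[t]^d$ put $X_e=X_{e_1}\times\dots\times X_{e_d}$. Fix a map $c\colon[n]^d\setminus X^d\to[k]$.
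Every $a\colon[t]^d\to[k]$ determines a word $w_a\colon[n]^d\to[k]$ that extends $c$ and equals $a(e)$ on $X_e$. The set of all these
words is a \textit{polynomial subspace of order $t$}. Call $e\in[t]^d$ \textit{peaked} if its largest entry occurs exactly once.
The \textit{core} of the polynomial subspace consists of those $w_a$ for which $a(e)=1$ whenever $e$ is not peaked.

\begin{thm} \label{t4}
For all positive integers $k,d,t$ and every $0<\delta\leq1$ there is an integer $N$ such that, for $n\geq N$, every subset of
$[k]^{[n]^d}$ of density at least $\delta$ contains the core of a polynomial subspace of order $t$.
\end{thm}

With the whole subspace in place of its core, this would be the density polynomial Hales--Jewett Conjecture of V. Bergelson \cite{B}.
Its coloring version is due to V. Bergelson and A. Leibman \cite{BL}, and \cite{BR,RDT,Z} contain recent work and further references.
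We do \textit{not} prove that conjecture. For $d=2$ the core leaves the $t^2-t$ off-diagonal variables free, and to free even one
diagonal variable would be to prove the quadratic case.

We briefly describe the proofs. The chains transversal to a given chain form a set of density at least $\gamma$, which we call a
cell. Cells restrict to cells on intervals of the lattice, and this gives the lower bound. In the other direction, a dense family is
dense in some cell. A cell has coordinates that split into two groups, and the alphabet of the second group depends on the size of the
first. We apply the density Hales--Jewett Theorem once to each group, on widely separated scales. Theorem \ref{t4} uses $t$ scales in
the same way. The separation of scales is a standard device; it appears in S. Shelah's proof of the Hales--Jewett Theorem \cite{Sh},
and a related peeling argument is used by L. Versteegen \cite{V} for graph codes.

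The density Hales--Jewett Theorem is the only deep ingredient in the proofs of the three theorems. Since it is applied to very large
alphabets, the resulting bounds are poor and we do not record them.


\section{Background material}

Let $\Sigma$ be a nonempty finite set and $m\geq0$. An \textit{$m$-dimensional combinatorial subspace} of $\Sigma^n$ is specified by
pairwise disjoint nonempty \textit{wildcard sets} $X_1,\dots,X_m\subseteq[n]$ and by a letter at each remaining coordinate. It consists
of all words that have the specified letters and are constant on each wildcard set. For $m=1$ we speak of a
\textit{combinatorial line}, and for $m=0$ we get a single word.

We use the density Hales--Jewett Theorem of Furstenberg and Katznelson \cite{FK2} in its multidimensional form. Combinatorial proofs
are given in \cite{Pol} and in \cite[Theorem 1 and Proposition 3]{DKT}. The cases $|\Sigma|=1$ and $m=0$ are trivial.

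\begin{prop} \label{p5}
For all integers $k\geq1$, $m\geq0$ and every $0<\delta\leq1$ there is a positive integer $\mdhj(k,m,\delta)$ such that, if $|\Sigma|=k$
and $n\geq\mdhj(k,m,\delta)$, then every subset of $\Sigma^n$ of density at least $\delta$ contains an $m$-dimensional combinatorial subspace.
\end{prop}

We need two classical counts. The number of $a$-dimensional subspaces of $\ff^{a+b}$ is $q^{ab}\eta_{a+b}/(\eta_a\eta_b)$. Choosing
$L_0$, then $L_h$, and then the intermediate members of a chain, we obtain
\begin{equation} \label{e3}
|\ch(r,p)|=q^{r(j+p)+jp}\,\frac{\eta_{r+j+p}}{\eta_r\,\eta_j\,\eta_p}\,|\ch(0,0)|.
\end{equation}
The number of generators of $H_n$ is $\prod_{i=0}^{n-1}(q^i+1)$. The general linear group acts transitively on $\ch(r,p)$ and, by Witt's
Theorem, the isometry group of $H_n$ acts transitively on $\cG_n$. See \cite{T} for these facts.

Transitivity enters through the following observation.

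\begin{fact} \label{f6}
Let a finite group act transitively on a finite set $\Omega$, and let $A,C\subseteq\Omega$ with $C\neq\varnothing$. Then
$|A\cap gC|\geq\dens(A)|C|$ for some group element $g$.
\end{fact}

Indeed, $\dens(A)|C|$ is the average of $|A\cap gC|$ over the group.

Let $\cA\subseteq\ch(r,p)$, $s\leq r$ and $s'\leq p$. An \textit{$(s,s')$-interval} is a pair $U\subseteq W$ of subspaces of
$\ff^{r+j+p}$ with $\dim U=r-s$ and $\dim W=r+j+s'$. A chain $L$ \textit{lies in} the interval if $U\subseteq L_0$ and $L_h\subseteq W$.
We set
\[ \cA[U,W]=\{(L_0/U,\dots,L_h/U): L\in\cA \text{ lies in the interval}\}, \]
which is a family of chains of level $s$ in $W/U$. By Fact \ref{f6}, for some $(s,s')$-interval this family has density at least
$\dens(\cA)$. A copy of a configuration in $\cA[U,W]$ lifts to a copy in $\cA$. This proves the monotonicity of $\ex$ claimed in the
introduction, and so
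\begin{equation} \label{e4}
\pi(\fF)=\inf_{r,p}\ex(r,p,\fF).
\end{equation}
The same argument, applied to the set of generators that contain a given totally singular subspace, shows that $\ex^+(n,\fF)$ is
non-increasing in $n$. Hence $\pi^+(\fF)=\inf_n\ex^+(n,\fF)$.


\section{Preliminary tools}

This section contains two lemmas on product spaces. The first is a product form of Proposition \ref{p5} in which each alphabet may
depend on the lengths of the preceding factors. Its proof is the usual induction that leads from lines to subspaces, as in
\cite{FK2} and \cite[Proposition 3]{DKT}.

\begin{lem} \label{l7}
Let $t\geq1$ and $m_1,\dots,m_t\geq0$ be integers and let $0<\delta\leq1$. Suppose that for every $i\in[t]$ and all positive integers
$n_1,\dots,n_{i-1}$ we are given a nonempty finite set $\Sigma_i=\Sigma_i(n_1,\dots,n_{i-1})$. Then there are positive integers
$n_1,\dots,n_t$ such that every subset of $\Sigma_1^{n_1}\times\dots\times\Sigma_t^{n_t}$ of density at least $\delta$ contains a set
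$S_1\times\dots\times S_t$, where $S_i$ is an $m_i$-dimensional combinatorial subspace of $\Sigma_i^{n_i}$.
\end{lem}
\begin{proof}
For $t=1$ this is Proposition \ref{p5}. Let $t\geq2$, and let $n_1,\dots,n_{t-1}$ be given by the inductive hypothesis for the density
$\delta/2$. These numbers determine both $D=\Sigma_1^{n_1}\times\dots\times\Sigma_{t-1}^{n_{t-1}}$ and $\Sigma_t$. Put
\[ n_t=\mdhj\big(|\Sigma_t|,m_t,\delta2^{-|D|-1}\big). \]
Let $A\subseteq D\times\Sigma_t^{n_t}$ have density at least $\delta$. The words $y\in\Sigma_t^{n_t}$ whose section
$A^y=\{x\in D:(x,y)\in A\}$ has density at least $\delta/2$ form a set of density at least $\delta/2$. Each such section contains a
product $S_1\times\dots\times S_{t-1}$ of the required kind. As $D$ has $2^{|D|}$ subsets, a single product is contained in $A^y$
for a set of words $y$ of density at least $\delta2^{-|D|-1}$. That set contains an $m_t$-dimensional combinatorial subspace $S_t$, and
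then $S_1\times\dots\times S_t\subseteq A$.
\end{proof}

The second lemma lets us prescribe the letters on a block of coordinates at a small cost in density. It is a variant of
\cite[Lemma 4]{DKT}. If $A\subseteq[k]^I$, $J\subseteq I$ and $u\in[k]^J$, we write $A_u=\{z\in[k]^{I\setminus J}:u\cup z\in A\}$.

\begin{lem} \label{l8}
Let $\ee>0$, and let $I_1,\dots,I_\ell$ be pairwise disjoint $M$-element subsets of a finite set $I$, where $\ell\geq\ee^{-2}k^M$.
Then for every $A\subseteq[k]^I$ there is $i\in[\ell]$ such that $\dens(A_u)\geq\dens(A)-\ee$ for all $u\in[k]^{I_i}$.
\end{lem}
\begin{proof}
Give $[k]^I$ the uniform measure and set $g_i(w)=\dens(A_{w|I_i})-\dens(A)$. The function $g_i$ is the orthogonal projection of
$\mathbf{1}_A$ onto the space of mean-zero functions of the coordinates in $I_i$. These spaces are pairwise orthogonal, and so
$\sum_i\|g_i\|_2^2\leq1$. For some $i$ we therefore have $\|g_i\|_\infty^2\leq k^M\|g_i\|_2^2\leq k^M/\ell\leq\ee^2$.
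\end{proof}


\section{Proof of Theorem \ref{t2}}

Let $V$ be a space of dimension $r+j+p$ and $K$ a chain of level $p$ in $V$. The \textit{cell} $\cC(K)$ is the set of chains of level $r$
that are transversal to $K$. Thus a configuration is affine if and only if it is contained in a cell.

\subsection{The structure of cells}

Choose a basis so that
\begin{equation} \label{e5}
V=\ff^r\oplus\ff^j\oplus\ff^p \ \ \text{ and } \ \ K_i=0\oplus E_i\oplus\ff^p,
\end{equation}
where $E_i$ is spanned by the first $t_i$ basis vectors of $\ff^j$. The existence of such a basis shows that any two cells with the
same parameters $r,p$ are carried onto each other by a linear isomorphism. Given linear maps $G\colon\ff^r\to\ff^j\oplus\ff^p$ and
$Z\colon\ff^j\to\ff^p$, let $L(G,Z)$ be the chain with members
\begin{equation} \label{e6}
L_i(G,Z)=\{(u,Gu):u\in\ff^r\}+\{(0,b,Zb):b\in E_i\}.
\end{equation}

\begin{lem} \label{l9}
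The map $(G,Z)\mapsto L(G,Z)$ is a bijection onto $\cC(K)$. Consequently, every cell of $\ch(r,p)$ has density
\[ \gamma(r,p)=\frac{\eta_r\,\eta_j\,\eta_p}{\eta_{r+j+p}\,|\ch(0,0)|}. \]
We have $\gamma(r,p)\geq\gamma$, and $\gamma(r,p)\to\gamma$ as $r,p\to\infty$.
\end{lem}
\begin{proof}
Every chain of the form \eqref{e6} satisfies \eqref{e1}. Conversely, let $L\in\cC(K)$. Then $L_0$ is a complement of $K_h$, so it is
the graph of a unique map $G$. Since $L_0\subseteq L_i$, we have $L_i=L_0\oplus(L_i\cap K_h)$ and $\dim(L_i\cap K_h)=t_i$.
The second condition in \eqref{e1} now says that the projection to $\ff^j$ maps $L_i\cap K_h$ isomorphically onto $E_i$. Hence
$L_h\cap K_h$ is the graph of a unique map $Z$, and $L_i\cap K_h$ is the graph of the restriction of $Z$ to $E_i$.

It follows that $|\cC(K)|=q^{r(j+p)+jp}$, and \eqref{e3} gives the density. The last two claims hold because $\eta_a$ decreases to
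$\eta>0$.
\end{proof}

The next lemma is used in both directions of Theorem \ref{t2}.

\begin{lem} \label{l10}
Let $\cC$ be a cell of $\ch(r,p)$, and let $U\subseteq W$ be an $(s,s')$-interval in which some member of $\cC$ lies. Then $\cC[U,W]$ is
a cell in $W/U$.
\end{lem}
\begin{proof}
Write $\cC=\cC(K)$ and $V=\ff^{r+j+p}$. By Lemma \ref{l9}, every $L\in\cC$ satisfies $L_0\cap K_h=0$ and $L_h+K_0=V$. The assumption on
the interval therefore gives
\[ U\cap K_h=0 \ \ \text{ and } \ \ W+K_0=V. \]
Put $K_i'=K_i\cap W$. The second equality implies that $\dim K_i'=s'+t_i$ and $K_i'+K_0=K_i$. The first implies that the quotient map
$\rho\colon W\to W/U$ is injective on $K_h'$. So the spaces $\bar K_i=\rho(K_i')$ form a chain $\bar K$ of level $s'$ in $W/U$.

Let $L$ be any chain of level $r$ that lies in the interval. As $U\subseteq L_i\subseteq W$, we have
$\rho(L_i)\cap\bar K_h=\rho(L_i\cap K_h)$. By the injectivity of $\rho$ on $K_h'$, the chain $\rho(L)$ is transversal to $\bar K$ if and
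only if
\begin{equation} \label{e7}
L_0\cap K_h=0 \ \ \text{ and } \ \ (L_i\cap K_h)+K_0'=K_i' \ \text{ for every } i.
\end{equation}
Adding $K_0$ to the second condition in \eqref{e7} gives the second condition in \eqref{e1}. Intersecting the latter with $W$ gives
back the former, by the modular law. Thus \eqref{e7} and \eqref{e1} are equivalent, and $\cC[U,W]=\cC(\bar K)$.
\end{proof}

\subsection{Dense families contain cells}

The main step is the following.

\begin{prop} \label{p11}
For all $s,s'\geq0$ and every $0<\delta\leq1$ there are $r\geq s$ and $p\geq s'$ such that, for every $\cA\subseteq\ch(r,p)$ of density at
least $\delta$, there is an $(s,s')$-interval $U\subseteq W$ for which $\cA[U,W]$ contains a cell.
\end{prop}
\begin{proof}
Apply Lemma \ref{l7} with $t=2$, $m_1=s'$, $m_2=s$, $\Sigma_1=\ff^j$ and $\Sigma_2(n_1)=\ff^{j+n_1}$. Set $p=n_1$ and $r=n_2$. Since the
required combinatorial subspaces exist, $p\geq s'$ and $r\geq s$.

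Let $\cA\subseteq\ch(r,p)$ have density at least $\delta$. By Fact \ref{f6} there is a cell $\cC=\cC(K)$ with
$|\cA\cap\cC|\geq\delta|\cC|$. We use the coordinates \eqref{e5} for this cell. We regard a map $Z$ as the sequence of the $p$ rows of its
matrix, which is a word in $\Sigma_1^p$. We regard a map $G$ as the sequence of the $r$ columns of its matrix, which is a word in
$\Sigma_2^r$. By Lemma \ref{l9}, the set $\{(Z,G):L(G,Z)\in\cA\}$ has density at least $\delta$. So it contains a product $S_1\times S_2$
of combinatorial subspaces of dimensions $s'$ and $s$.

Fix $Z_0\in S_1$ and $G_0\in S_2$. Let $P\subseteq\ff^p$ be the span of the indicator vectors of the wildcard sets of $S_1$. Let
$R\subseteq\ff^r$ consist of the vectors whose coordinates sum to zero over each wildcard set of $S_2$. Then $\dim P=s'$, $\dim R=r-s$, and
\begin{equation} \label{e8}
S_1=\{Z:(Z-Z_0)(\ff^j)\subseteq P\}, \qquad S_2=\{G:(G-G_0)(R)=0\}.
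\end{equation}
Viewing $P$ as a subspace of $K_0$, define
\[ U=\{(u,G_0u):u\in R\} \ \ \text{ and } \ \ W=L_h(G_0,Z_0)\oplus P. \]
This is an $(s,s')$-interval, and $L(G_0,Z_0)$ lies in it. By Lemma \ref{l10}, $\cC[U,W]$ is a cell.

It remains to show that every member $L(G,Z)$ of $\cC$ that lies in the interval belongs to $\cA$. The inclusion $U\subseteq L_0(G,Z)$
means that $G$ and $G_0$ agree on $R$, so $G\in S_2$. For every $b\in\ff^j$ the vector $(0,b,Zb)$ belongs to
\[ W\cap K_h=\{(0,b',Z_0b'):b'\in\ff^j\}\oplus P. \]
Hence $Zb-Z_0b\in P$, and so $Z\in S_1$. Therefore $L(G,Z)\in\cA$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t2}]
Suppose that $\fF$ has an affine member $\cF\subseteq\ch(s,s')$. Let $0<\delta\leq1$ and take $r,p$ from Proposition \ref{p11}. The
configuration $\cF$ is contained in a cell, and all cells with parameters $s,s'$ are isomorphic. So every subset of $\ch(r,p)$ of density
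at least $\delta$ contains a copy of $\cF$. By \eqref{e4} we get $\pi(\fF)<\delta$, and thus $\pi(\fF)=0$.

Suppose next that no member of $\fF$ is affine. By Lemma \ref{l10}, a configuration that has a copy inside a cell is itself contained
in a cell. So cells contain no copy of a member of $\fF$, and Lemma \ref{l9} gives $\ex(r,p,\fF)\geq\gamma(r,p)\geq\gamma$ for all $r,p$.

Finally, for $r\geq1$ let $\fF_r$ be the collection of all non-affine configurations contained in $\ch(r,r)$. It is nonempty, because for
every $K$ there is a chain $L\in\ch(r,r)$ with $L_0\cap K_h\neq0$, and so $\ch(r,r)\in\fF_r$. A nonempty subset of $\ch(r,r)$ with no
copy of a member of $\fF_r$ must be affine. Hence
\[ \gamma\leq\pi(\fF_r)\leq\ex(r,r,\fF_r)\leq\gamma(r,r), \]
and the right-hand side tends to $\gamma$.
\end{proof}


\section{Proof of Theorem \ref{t4}}

\subsection{The parameters}

Given $n_1,\dots,n_{i-1}$, put $N_{i-1}=n_1+\dots+n_{i-1}$, with $N_0=0$. Let $R_i$ be the set of $d$-tuples with entries in
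$[N_{i-1}]\cup\{*\}$ in which the symbol $*$ occurs exactly once, and let $\Sigma_i=[k]^{R_i}$. (If $R_i$ is empty, then $\Sigma_i$ has one
element.) Let $n_1,\dots,n_t$ be given by Lemma \ref{l7} for these alphabets, for $m_1=\dots=m_t=1$, and for the density $\delta/2$. Set
\[ M=n_1+\dots+n_t \ \ \text{ and } \ \ N=M\big\lceil4\delta^{-2}k^{M^d}\big\rceil. \]
The intervals $J_i=\{N_{i-1}+1,\dots,N_{i-1}+n_i\}$ partition $[M]$, and we index the coordinates of $\Sigma_i^{n_i}$ by $J_i$.

With every $y=(y_1,\dots,y_t)\in\prod_{i=1}^t\Sigma_i^{J_i}$ we associate a word $u_y\colon[M]^d\to[k]$ as follows. Let $x\in[M]^d$, and
let $J_i$ be the interval that contains the largest entry of $x$. If exactly one position of $x$ carries an entry from $J_i$, let $b$ be
this entry, let $x^*\in R_i$ be obtained by replacing it with $*$, and set $u_y(x)=y_i(b)(x^*)$. In all other cases set $u_y(x)=1$.

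\subsection{The subspace}

Let $n\geq N$ and let $A\subseteq[k]^{[n]^d}$ have density at least $\delta$. Choose $N/M$ pairwise disjoint intervals of length $M$ in
$[n]$. Their $d$-th Cartesian powers are pairwise disjoint. By Lemma \ref{l8}, one of these intervals, say $T$, satisfies
$\dens(A_u)\geq\delta/2$ for every $u\in[k]^{T^d}$. We identify $T$ with $[M]$ by translation.

In particular $\dens(A_{u_y})\geq\delta/2$ for every $y$. Averaging over $y$, we find $z\in[k]^{[n]^d\setminus T^d}$ such that the set
\[ B=\Big\{y\in\prod_{i=1}^t\Sigma_i^{J_i}:u_y\cup z\in A\Big\} \]
has density at least $\delta/2$. By the choice of $n_1,\dots,n_t$, the set $B$ contains a product $\ell_1\times\dots\times\ell_t$ of
combinatorial lines. Let $X_i\subseteq J_i$ be the wildcard set of $\ell_i$, and let $X=X_1\cup\dots\cup X_t$. For $\sigma\in\Sigma_i$ write
$\ell_i(\sigma)$ for the point of $\ell_i$ that has the letter $\sigma$ on $X_i$. Put $y^0=(\ell_1(\mathbf{1}),\dots,\ell_t(\mathbf{1}))$,
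where $\mathbf{1}$ is the constant function with value $1$. Let $c$ be the restriction of $u_{y^0}\cup z$ to $[n]^d\setminus X^d$.

We claim that $A$ contains the core of the polynomial subspace determined by $X_1,\dots,X_t$ and $c$. Let $a\colon[t]^d\to[k]$ be equal
to $1$ on all tuples that are not peaked. For $i\in[t]$ define $\sigma_i\in\Sigma_i$ as follows. Suppose that $\xi\in R_i$ has all its
entries in $X\cup\{*\}$. Form $e\in[t]^d$ by replacing $*$ with $i$ and each entry from $X_{i'}$ with $i'$, and set $\sigma_i(\xi)=a(e)$.
For all other $\xi\in R_i$ set $\sigma_i(\xi)=1$. The point $y=(\ell_1(\sigma_1),\dots,\ell_t(\sigma_t))$ belongs to $B$, so it suffices
to verify that $u_y\cup z=w_a$. Outside $T^d$ both words equal $z$.

Let $x\in X_e$ and let $i$ be the largest entry of $e$. The positions at which $x$ has an entry from $J_i$ are exactly those at which $e$
equals $i$. If $e$ is peaked, then $u_y(x)=\sigma_i(x^*)=a(e)$. If $e$ is not peaked, then $u_y(x)=1=a(e)$.

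Now let $x\in[M]^d\setminus X^d$, and let $b\in J_i$ be its largest entry. If at least two positions of $x$ carry entries from $J_i$, then
$u_y(x)=u_{y^0}(x)=1$. Suppose that only one does. If $b\notin X_i$, then $y_i(b)=y_i^0(b)$, and so $u_y(x)=u_{y^0}(x)$. If $b\in X_i$, then
some other entry of $x$ lies outside $X$, and so $u_y(x)=\sigma_i(x^*)=1=u_{y^0}(x)$. In each case $u_y(x)=c(x)$. This proves the claim,
and with it Theorem \ref{t4}. \qed

\medskip

In an exterior power the variables that are not peaked play no role. There we obtain a full density theorem.

\begin{cor} \label{c12}
For all positive integers $d,t$ and every $0<\delta\leq1$ there is an integer $N$ such that, for $n\geq N$, every subset of
$\Lambda^d(\ff^n)$ of density at least $\delta$ contains a translate of $\Lambda^d(Y)$ for some $t$-dimensional subspace $Y$ of $\ff^n$.
\end{cor}
\begin{proof}
Identify $[q]$ with $\ff$ so that the letter $1$ corresponds to zero, and let $f_1,\dots,f_n$ be the standard basis of $\ff^n$. The map
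\[ \Phi(w)=\sum_{i_1<\dots<i_d}w(i_1,\dots,i_d)\,f_{i_1}\wedge\dots\wedge f_{i_d} \]
is a linear surjection from $\ff^{[n]^d}$ onto $\Lambda^d(\ff^n)$, so taking preimages preserves density. By Theorem \ref{t4}, the
preimage of the given set contains the core of a polynomial subspace of order $t$. The vectors $v_i=\sum_{b\in X_i}f_b$ are linearly
independent; let $Y$ be their span.

A strictly increasing tuple $e\in[t]^d$ is peaked. Moreover $X_e$ consists of strictly increasing tuples, and so
$\Phi(\mathbf{1}_{X_e})=v_{e_1}\wedge\dots\wedge v_{e_d}$. Thus, if $a\colon[t]^d\to\ff$ is supported on the strictly increasing tuples, then
$w_a$ belongs to the core and
\[ \Phi(w_a)=\Phi(w_0)+\sum_{e_1<\dots<e_d}a(e)\,v_{e_1}\wedge\dots\wedge v_{e_d}. \]
These points make up $\Phi(w_0)+\Lambda^d(Y)$.
\end{proof}


\section{Proof of Theorem \ref{t3}}

For $K\in\cG_n$ let $\cC^+(K)$ be the set of generators that meet $K$ trivially. By transitivity, any two such sets are carried onto each
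other by an isometry. For $K=0\oplus\ff^n$ the members of $\cC^+(K)$ are the graphs
\[ L(M)=\{(x,Mx):x\in\ff^n\} \]
of the matrices $M$ with $x\cdot Mx=0$ for all $x$, that is, of the alternating matrices. So each set $\cC^+(K)$ has density
\begin{equation} \label{e9}
\gamma^+(n)=\frac{q^{n(n-1)/2}}{\prod_{i=0}^{n-1}(q^i+1)}=\prod_{i=0}^{n-1}(1+q^{-i})^{-1},
\end{equation}
which decreases to $\gamma^+$. We identify $\Lambda^2(\ff^n)$ with the space of alternating matrices by $u\wedge v\mapsto uv^T-vu^T$. This is
an isomorphism in every characteristic.

Suppose first that $\fF$ has an affine member $\cF\subseteq\cG_m$. We may assume that $\cF\subseteq\cC^+(0\oplus\ff^m)$. Let
$0<\delta\leq1$, let $n$ be large, and let $\cA\subseteq\cG_n$ have density at least $\delta$. By Fact \ref{f6}, after applying an isometry
we may assume that $\{M:L(M)\in\cA\}$ has density at least $\delta$ in $\Lambda^2(\ff^n)$. By Corollary \ref{c12}, this set contains
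$M_0+\Lambda^2(Y)$ for some subspace $Y$ with a basis $v_1,\dots,v_m$. The isometry $(x,y)\mapsto(x,y-M_0x)$ sends $L(M)$ to $L(M-M_0)$, so we
may also assume that $M_0=0$.

The space $U=\{(x,0):x\cdot v_i=0\text{ for all }i\in[m]\}$ is totally singular of dimension $n-m$, and $U^\perp=\ff^n\oplus Y$. The map
\[ \Big(x,\sum_{i=1}^m y_iv_i\Big)\longmapsto\big((x\cdot v_i)_{i=1}^m,(y_i)_{i=1}^m\big) \]
induces an isometry from $U^\perp/U$ onto $H_m$. Let $(a_{il})$ be an alternating $m\times m$ matrix and put
$M=\sum_{i,l}a_{il}v_iv_l^T\in\Lambda^2(Y)$. Then $L(M)$ belongs to $\cA$ and contains $U$, and its image in $H_m$ is the graph of $(a_{il})$.
So $\cA$ contains a copy of $\cC^+(0\oplus\ff^m)$, and in particular a copy of $\cF$. Therefore $\pi^+(\fF)=0$.

Suppose next that a configuration $\cF\subseteq\cG_m$ has a copy in a set $\cC^+(K)\subseteq\cG_n$, with associated subspace $U$. Since $U$ is
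contained in a member of $\cC^+(K)$, we have $U\cap K=0$. Also $\dim(K\cap U^\perp)\geq m$. Hence the image $\bar K$ of $K\cap U^\perp$ in
$U^\perp/U$ is totally singular of dimension at least $m$, and so it is a generator. If $U\subseteq L\in\cC^+(K)$, then $(L/U)\cap\bar K$ is
the image of $L\cap K=0$. So $\cF$ is affine. It follows that if no member of $\fF$ is affine, then
$\ex^+(n,\fF)\geq\gamma^+(n)\geq\gamma^+$ for every $n$.

Finally, for $m\geq1$ let $\fF_m$ be the collection of all non-affine configurations contained in $\cG_m$. It contains $\cG_m$ itself. As in
the proof of Theorem \ref{t2}, we have $\gamma^+\leq\pi^+(\fF_m)\leq\ex^+(m,\fF_m)\leq\gamma^+(m)$, and the last assertion follows from
\eqref{e9}. \qed


\section{Consequences}

\subsection{Graphs}

Let $\Gamma(r,p)$ be the bipartite inclusion graph between the subspaces of $\ff^{r+1+p}$ of dimensions $r$ and $r+1$. Say that a graph $H$
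has \textit{density zero} if the largest proportion of the edges of $\Gamma(r,p)$ in an $H$-free subgraph tends to zero as $r,p\to\infty$.
Let $\Delta(r,p)$ be the bipartite graph with vertex classes $\ff^r\times\ff^{p\times r}$ and $\ff^p\times\ff^{p\times r}$ in which
\[ (y,X) \text{ is adjacent to } (z,X') \ \Longleftrightarrow \ X-X'=zy^T. \]

\begin{cor} \label{c13}
A nonempty graph $H$ without isolated vertices has density zero if and only if it is isomorphic to a subgraph of $\Delta(s,s)$ for some
$s$. Otherwise every $\Gamma(r,p)$ has an $H$-free subgraph with at least a proportion $(1-q^{-1})\eta$ of its edges. In particular, the
cycle of length six has density zero if and only if $q\geq3$.
\end{cor}
\begin{proof}
Take $\tau=(0,1)$. In \eqref{e6} write $Gu=(y^Tu,Xu)$ and $Zb=bz$. Then
\[ L_0=\{(u,y^Tu,Xu):u\in\ff^r\}, \ \ L_1=\{(u,b,(X-zy^T)u+bz):u\in\ff^r,\ b\in\ff\}. \]
So the edges in a cell form a graph isomorphic to $\Delta(r,p)$. Padding with zeros embeds $\Delta(r,p)$ in $\Delta(s,s)$ for
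$s\geq\max\{r,p\}$. If $H$ embeds in some $\Delta(s,s)$, then its edges form an affine configuration and Theorem \ref{t2} applies. If it does
not, then every cell is $H$-free and Lemma \ref{l9} applies.

Consider a cycle of length six in $\Gamma(r,p)$, and let $P_1,P_2,P_3$ be its vertices of dimension $r$. The three sums $P_i+P_l$, $i<l$, are
distinct and have dimension $r+1$. If $P_3\cap P_1\neq P_3\cap P_2$, then $P_3\subseteq P_1+P_2$, which is impossible. So the three spaces
contain a common subspace $U$ of dimension $r-1$, and they span a subspace $W$ of dimension $r+2$. Thus every such cycle is a copy of the
configuration formed by the vertices and the sides of the coordinate triangle in the projective plane of $\ff^3$.

This configuration is affine exactly when there is a point $K_0$ on none of the sides, together with a line $K_1$ through $K_0$ that
contains none of the vertices. Equivalently, there are two vectors in $\ff^3$ with no zero coordinate whose scalar product is zero.
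This happens if and only if zero is a sum of three nonzero elements of $\ff$, that is, if and only if $q\geq3$.
\end{proof}

\subsection{Configurations coming from the hypercube}

From now on $\tau=(0)$. Let $1\leq s\leq m$ and let $\cB$ be a nonempty family of $s$-element subsets of $[m]$. Denote by $\cF(\cB)$ the
configuration of the corresponding coordinate subspaces of $\ff^m$. When $\cB$ consists of all $s$-element sets, $\cF(\cB)$ is the analogue
of a daisy in the sense of \cite{BLM}.

\begin{cor} \label{c14}
We have $\pi(\{\cF(\cB)\})=0$ if and only if there is an $s\times m$ matrix over $\ff$ whose columns indexed by $B$ are linearly independent
for every $B\in\cB$. In particular, the daisy with parameters $s,m$ has Tur\'an density zero if and only if there is a linear MDS code over
$\ff$ of length $m$ and dimension $s$.
\end{cor}
\begin{proof}
The common complements of the members of $\cF(\cB)$ are precisely the kernels of such matrices. Now apply Theorem \ref{t2}.
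\end{proof}

\subsection{Configurations of points}

We do not know the value of $\pi$ for a general non-affine configuration. For configurations of points it can be read off from
\cite{GN}. The \textit{critical number} $\chi$ of $\cF\subseteq\ch(1,s')$ is the least codimension of a subspace of $\ff^{s'+1}$ that
contains no member of $\cF$. Geelen and Nelson proved that $\ex(1,p,\{\cF\})\to1-q^{1-\chi}$ as $p\to\infty$. Passing to higher levels does
not lower this value.

\begin{prop} \label{p15}
If $\cF\subseteq\ch(1,s')$ has critical number $\chi$, then $\pi(\{\cF\})=1-q^{1-\chi}$.
\end{prop}
\begin{proof}
The upper bound follows from \eqref{e4} and the theorem just quoted. For the lower bound let $r\geq1$, and choose $\chi-1$ linear
functionals on $\Lambda^r(\ff^{r+p})$ independently and uniformly at random. Let $\cA$ consist of those $L\in\ch(r,p)$ for which at least
one of them is nonzero on the line $\Lambda^r(L)$. The expected density of $\cA$ is $1-q^{1-\chi}$, so some choice achieves at least this
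density.

Let $U\subseteq W$ be a $(1,s')$-interval and let $\omega$ span $\Lambda^{r-1}(U)$. Composing our functionals with $v\mapsto\omega\wedge v$
gives $\chi-1$ functionals on $W/U$. Their common kernel has codimension at most $\chi-1$ and contains no member of $\cA[U,W]$. Hence $\cA$
contains no copy of $\cF$.
\end{proof}


\end{document}
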